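\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[linktocpage=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Cauchy Problem for Compressible Elastic Materials and Hyperbolic Systems with Multiple Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
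\maketitle

\begin{abstract}
We study the Cauchy problem for compressible hyperelastic materials and, more generally, for symmetrizable quasilinear $N\times N$ hyperbolic systems in dimension $d\ge2$. The classical theory requires data in $H^s$ with $s>s_{crit}=d/2+1$. We determine the symmetric linear parts for which this requirement can be lowered whatever the nonlinearity: they are exactly those whose characteristic polynomial has no linear factor. In that case well-posedness holds for $s>s_{crit}-\frac1{4N}$, with no assumption on multiplicities or curvature. For every strongly elliptic elastic material we prove well-posedness for displacement and velocity in $H^{s+1}\times H^s$, $s>s_0$, where
\[
s_0=2-\tfrac1{16}\quad\text{if } d=2,\qquad s_0=\tfrac52-\tfrac1{12}\quad\text{if } d=3 .
\]
For small strains of an isotropic material in $\R^3$, and for nonlinear Maxwell equations, $s>19/8$ suffices. The proof separates a conserved part of the solution from a part that obeys a Strichartz estimate, whose constant is unaffected by singularities of the slowness surface. We also prove norm inflation for every Saint Venant--Kirchhoff material when $3/2<s<17/8$. Thus the threshold $s=2$ of scalar wave equations is not the threshold for isotropic elastic waves.
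\end{abstract}

\tableofcontents

\section{Introduction}

Consider an elastic body that fills $\R^d$, $d\ge2$. Its particles are labelled by their reference positions $x$, and $U(t,x)$ is the displacement of the particle $x$ at time $t$. The material is described by a stored energy $W$, a smooth function on an open set $\cG\ni0$ of $d\times d$ matrices. The critical points of the action
\[
\int\!\!\int \frac12\,|\partial_tU|^2-W(\nabla U)\;dx\,dt
\]
are the solutions of
\be\label{el}
\partial_t^2U=\dv DW(\nabla U).
\ee
The acoustic tensor is the symmetric matrix $Q(G,\xi)$ given by
\[
w\cdot Q(G,\xi)\,w=D^2W(G)[w\otimes\xi,w\otimes\xi].
\]
We always assume strong ellipticity: $Q(G,\xi)>0$ for $G\in\cG$ and $\xi\ne0$. In terms of $v=\partial_tU$ and $G=\nabla U$, equation \eqref{el} reads
\be\label{el1}
\partial_tv=\dv DW(G),\qquad \partial_tG=\nabla v .
\ee
This is an instance of the first order system
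\be\label{sys}
\partial_tu+A^j(u)\,\partial_ju=0,\qquad u(0)=u_0 ,
\ee
where $u$ takes values in an open set $\cO\subset\R^N$ containing $0$, and the $A^j$ are smooth real matrices. Repeated indices are summed, and $A(u,\xi)=\xi_jA^j(u)$. The system is \emph{symmetrizable} if there is a smooth real symmetric matrix $S(u,\xi)>0$ on $\cO\times(\R^d\setminus0)$, homogeneous of degree zero in $\xi$, such that $SA$ is symmetric.

\begin{remark}[Terminology]\label{terms}
Let $s>d/2$. We call \eqref{sys} well-posed in $H^s$ on $\cO$ if the following holds. For every compact $K_0\subset\cO$ and $R>0$ there is $T>0$ such that each $u_0$ with values in $K_0$ and $\|u_0\|_{H^s}\le R$ has a solution, with values in a compact subset of $\cO$, satisfying
\[
u\in C([0,T];H^s),\qquad \nabla u\in L^1([0,T];L^\infty).
\]
The solution is unique in this class, and $u_0\mapsto u$ is continuous from $H^s$ to $C([0,T];H^s)$ on this set of data.

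We speak of norm inflation in $H^s$ if for every $\varepsilon>0$ there is a smooth solution on an interval $[0,t_*]$, with compactly supported data, such that
\[
t_*<\varepsilon,\qquad \sup|u|<\varepsilon,\qquad \|u(0)\|_{H^s}<\varepsilon,\qquad \|u(t_*)\|_{H^s}>1/\varepsilon .
\]
This rules out well-posedness on any neighborhood of $0$. For \eqref{el}, both notions refer to $u=(\partial_tU,\nabla U)$ with $(U,\partial_tU)\in H^{s+1}\times H^s$.
\end{remark}

Well-posedness for $s>s_{crit}=d/2+1$ is classical; see Kato \cite{Kato} and, for elasticity, Hughes, Kato and Marsden \cite{HKM}. The question addressed here is for which systems one can go below $s_{crit}$, and whether general elastic materials are among them.

For wave equations with a single characteristic cone the answer is known. After the work of Bahouri and Chemin \cite{BC} and Tataru \cite{Tat}, Smith and Tataru \cite{ST} reached $s>7/4$ for $d=2$ and $s>2$ for $d=3$, and the latter is sharp by Lindblad \cite{Lind}. The theory has been extended to compressible fluids, where one cone is coupled to transport \cite{DLMS,Wang,AZ,Zh1}. Andersson and Kapitanski \cite{AK} went below $s_{crit}$ for incompressible neo-Hookean materials, and related results for incompressible magnetohydrodynamics are in \cite{Zh2,Gi}. For \eqref{el} in $\R^3$, An, Chen and Yin \cite{ACYin} proved ill-posedness for $U\in H^3$, that is, $s=2$. An, Chen and Yu \cite{ACYu} treated the special class of admissible harmonic materials, with the divergence part of $U$ in $H^{3+}$ and the curl part in $H^{4+}$. Schippa and Schnaubelt \cite{SS} went below $s_{crit}$ for anisotropic Maxwell equations under structural assumptions on the material law.

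As far as we know, the exponent of \cite{HKM} has not been improved for general materials, even isotropic ones at small strain. The obstacle is that the eigenvalues of $A(u,\xi)$ change multiplicity. A small strain can split the double shear speed and create conical points, together with points of vanishing curvature, all of which move with the solution. There is then no smooth diagonalization from which to build a parametrix.

\medskip

Our plan resembles that of \cite{AK}. The energy estimates reduce the problem to a bound for
\be\label{control}
\int_0^T\|\nabla u(t)\|_\infty\,dt .
\ee
In \cite{AK} this bound is obtained by splitting the system, in material coordinates, into two parts. One part propagates and satisfies a constant coefficient Strichartz estimate. The other has speed zero and is measured in a H\"older-type norm. We make a similar splitting at each frequency $\lambda$, on space-time boxes of side $\lambda^{-1/2}$, where the coefficients can be frozen. Frequency dependent time intervals of this kind were introduced in \cite{BC,Tat}.

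This requires a decay estimate that is uniform over all frozen systems. Integrating in the radial frequency variable only, we reduce it to a bound
\be\label{intro-D}
\big|\{\theta\in \mathbb S^{d-1}:\ y\cdot\theta\text{ is within }\delta\text{ of a propagation speed in the direction }\theta\}\big|\lesssim\delta^\sigma ,
\ee
uniformly in $y\in\R^d$. No eigenvalue or eigenprojection is ever differentiated. In Section~\ref{inter} we deduce \eqref{intro-D} from sublevel estimates for the characteristic polynomial, and in Section~\ref{below} we show that it gives well-posedness for $s>s_{crit}-\sigma/4$. For constant coefficients, the link between decay and the absence of hyperplanes in the characteristic variety is known in qualitative form \cite[Chapter~3]{Rauch}, and the rate $t^{-1/2}$ in crystal optics is due to Liess \cite{Liess}. Section~\ref{infl} contains the counterexamples.

We can now state the main results.

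\begin{theorem}\label{main1}
Let $d\ge2$.
\begin{enumerate}
\item[a)] Let \eqref{sys} be symmetrizable. The set of $u$ for which the polynomial $\det(\tau-A(u,\xi))$ in $(\tau,\xi)$ has no linear factor is open. If it contains $0$, then on this set \eqref{sys} is well-posed in $H^s$ for
\[
s>\frac d2+1-\frac1{4N}.
\]
\item[b)] Let $A_0^1,\dots,A_0^d$ be symmetric matrices such that $\det(\tau-\xi_jA_0^j)$ has a linear factor. Then there is a system \eqref{sys}, with $A^j(u)$ symmetric and $A^j(0)=A^j_0$, that has norm inflation in $H^s$ for all $\frac d2<s<\frac d2+1$.
\item[c)] For $d=2$ and each $N\ge2$ there is a system as in a) that has norm inflation for $1<s<2-\frac1{2N}$.
\end{enumerate}
\end{theorem}

The characteristic polynomial of \eqref{el1} is divisible by $\tau$, but the corresponding modes are controlled by a conservation law. Put
\[
s_0=\begin{cases}2-\frac1{16}&\text{if } d=2,\\[2pt] \frac d2+1-\frac1{4d}&\text{if } d\ge3.\end{cases}
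\]
The Saint Venant--Kirchhoff material with speeds $c_1>c_2>0$ is the isotropic material
\be\label{svk}
W=\frac{c_1^2-2c_2^2}{2}(\tr E)^2+c_2^2\tr E^2,\qquad E=\tfrac12(F^TF-I),\quad F=I+G .
\ee

\begin{theorem}\label{main2}\
\begin{enumerate}
\item[a)] For every strongly elliptic $W$, equation \eqref{el} is well-posed on $\R^d\times\cG$ for $s>s_0$.
\item[b)] Let $d=3$ and $Q(0,\xi)=c_2^2|\xi|^2I+(c_1^2-c_2^2)\,\xi\otimes\xi$ with $c_1>c_2>0$. Then there is a neighborhood $\cG_0$ of $0$ such that \eqref{el} is well-posed on $\R^3\times\cG_0$ for $s>19/8$.
\item[c)] Let $d=3$. Every material \eqref{svk} has norm inflation for $3/2<s<17/8$. There is a frame indifferent, transversely isotropic material that has norm inflation for $3/2<s<9/4$.
\end{enumerate}
\end{theorem}

Maxwell's equations are treated in Corollary~\ref{max}. Parts a) and b) of Theorem~\ref{main1} decide for which linear parts the classical exponent can always be lowered, and part c) shows that in the plane the gain is optimal up to a factor of two. We do not determine the exact thresholds. For instance, the range $17/8\le s\le19/8$ remains open for \eqref{svk}.

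\section{Above the critical regularity: $s>\frac d2+1$}

\subsection{Preliminary notes}

We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_\infty$ for the supremum norm and $[\,\cdot\,]_\alpha$ for the H\"older seminorm, all in $x$. The Littlewood--Paley decomposition is $1=\sum\Delta_\lambda$, $\lambda=1,2,4,\dots$. The symbol of $\Delta_\lambda$ is supported in $\lambda/2\le|\xi|\le2\lambda$ if $\lambda\ge2$, and in $|\xi|\le2$ if $\lambda=1$. We fix a real radial $\beta\in C_c^\infty(\R^d\setminus0)$ equal to $1$ for $1/4\le|\xi|\le4$. Implicit constants may depend on the system, on the exponents, and on a compact set $K\subset\cO$ in which $u$ takes its values.

\medskip
\noindent{\bf Assumption I.} The system \eqref{sys} is symmetrizable.

\medskip
\noindent{\bf Assumption II.} We are given constant matrices $B^j$, with $B(\xi)=\xi_jB^j$ and $V(\xi)=\ker B(\xi)\subset\R^N$. Either $B=0$, or else $A^j=D\mathcal F^j$ for some fluxes $\mathcal F^j(u)$ and, for all $u\in\cO$ and $\xi\ne0$,
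\be\label{invol}
B(\xi)A(u,\xi)=0,\qquad A(u,\xi)\text{ is injective on }V(\xi).
\ee

\medskip
In the second case $B(\partial)=B^j\partial_j$ is an involution in the sense of Dafermos \cite{Daf}. Assumption~II is not needed until Section~\ref{inter}.

\subsection{The Cauchy problem}

We use the following classical result; see \cite[Chapter~7]{Met} or \cite[Chapter~5]{Taylor}.

\begin{theorem}\label{classical}
Let Assumption I hold and $k>d/2+1$. If $u_0\in H^k$ takes values in a compact set $K\subset\cO$, then \eqref{sys} has a unique solution in $C([0,T];H^k)\cap C^1([0,T];H^{k-1})$, where $T>0$ depends only on $K$ and on a bound for $\|u_0\|_{H^k}$. Higher Sobolev regularity of the data persists.
\end{theorem}

\subsection{Energy estimates}

The estimates of this subsection are standard, but we need to know what the constants depend on. For a function $u$ on $[0,T]\times\R^d$ put
\[
L_u=\partial_t+A^j(u)\partial_j,\qquad b(t)=\|\nabla_{t,x}u(t)\|_\infty ,
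\]
and suppose that
\be\label{boot}
u(t,x)\in K,\qquad [u(t)]_{1/2}\le M,\qquad \int_0^Tb(t)\,dt\le1 .
\ee

\begin{lemma}\label{dyadic}
There is $T_0=T_0(K,M)\in(0,1]$ with the following property. If \eqref{boot} holds with $T\le T_0$, and $w\in C^1([0,T];L^2)$ has its spectrum in the support of $\Delta_\lambda$, then
\[
\|w(t)\|\lesssim\|w(0)\|+\int_0^t\|L_uw\|\,dt' .
\]
The constant is independent of $M$ and $\lambda$.
\end{lemma}

\begin{proof}
For a smooth matrix $a(u,\xi)$ with $\xi$-support in that of $\beta$, let $\check a$ be its inverse Fourier transform in $\xi$. Let $\Op(a)$ be the operator with kernel $\lambda^d\check a(u(t,x),\lambda(x-y))$. On $K$, the function $\check a(\cdot,z)$ and its Lipschitz constant decay rapidly in $z$. By Schur's test $\Op(a)$ is bounded on $L^2$, and for $0<\alpha\le1$,
\be\label{calc}
\|\Op(a)^*-\Op(a^*)\|_{L^2\to L^2}+\|\Op(a)\Op(a')-\Op(aa')\|_{L^2\to L^2}\lesssim\lambda^{-\alpha}[u(t)]_\alpha .
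\ee
Indeed, both differences arise from moving the point at which $u$ is evaluated from one end of a kernel to the other.

Let $\cR=\Op(S^{1/2}\beta)$ and $\lambda\ge2$. By \eqref{calc} with $\alpha=1/2$,
\[
\|w-\Op(S^{-1/2}\beta)\cR w\|\lesssim M\lambda^{-1/2}\|w\| .
\]
Hence $\|\cR w\|\simeq\|w\|$ for $\lambda\ge\lambda_0$, with some $\lambda_0=\lambda_0(K,M)\ge2$. Next, $A^j(u)\partial_jw=i\lambda\Op(A\beta)w$. Since $SA$ is symmetric, \eqref{calc} with $\alpha=1$ shows that $\lambda\,\cR^*\cR\Op(A\beta)$ differs from its adjoint by an operator of norm $O(b)$. Also $\partial_t\cR=O(b)$. Therefore
\[
\frac{d}{dt}\|\cR w\|^2\lesssim b\,\|w\|^2+\|L_uw\|\,\|w\|,
\]
and Gronwall's inequality proves the claim for $\lambda\ge\lambda_0$. For $\lambda<\lambda_0$ use $\|\partial_tw\|\lesssim\lambda_0\|w\|+\|L_uw\|$ and take $T_0=1/\lambda_0$.
\end{proof}

\begin{proposition}\label{energy}
Let $u\in C([0,T];H^r)$, $r\ge1$, solve \eqref{sys} and satisfy \eqref{boot}, with $T\le T_0$. Then
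\be\label{tame}
\sup_t\|u(t)\|_{H^r}+\sup_\lambda\lambda^r\|L_u\Delta_\lambda u\|_{L^1L^2}\le C_r\|u(0)\|_{H^r},
\ee
where $C_r\ge1$ does not depend on $M$. If $u'$ is a second such solution, then
\be\label{diff}
\sup_t\|u(t)-u'(t)\|\lesssim\|u(0)-u'(0)\| .
\ee
\end{proposition}

\begin{proof}
We have $L_u\Delta_\lambda u=[A^j(u),\Delta_\lambda]\partial_ju$. The commutator estimate \cite[Lemma~2.100]{BCD} states that, for $r>0$,
\[
\Big(\sum_\lambda\lambda^{2r}\|[g,\Delta_\lambda]\partial_jf\|^2\Big)^{1/2}\lesssim\|\nabla g\|_\infty\|f\|_{H^r}+\|\nabla f\|_\infty\|\nabla g\|_{H^{r-1}} .
\]
With $g=A^j(u)$ and $f=u$, the right side is $\lesssim b\,\|u\|_{H^r}$, by Moser's inequality $\|A^j(u)-A^j(0)\|_{H^r}\lesssim\|u\|_{H^r}$. Lemma~\ref{dyadic} and Minkowski's inequality give
\[
\|u(t)\|_{H^r}\lesssim\|u(0)\|_{H^r}+\int_0^tb\,\|u\|_{H^r}\,dt',
\]
and both parts of \eqref{tame} follow.

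For $z=u-u'$ we have $L_uz=(A^j(u')-A^j(u))\partial_ju'$ and
\[
L_u\Delta_\lambda z=[A^j(u),\Delta_\lambda\partial_j]z+\Delta_\lambda\big(\partial_j(A^j(u))\,z\big)+\Delta_\lambda L_uz .
\]
The commutator of a Lipschitz function with an operator of class $S^1_{1,0}$ is bounded on $L^2$ by a multiple of the Lipschitz norm \cite{CM}, \cite[\S3.6]{Taylor}. Apply this to $\sum\pm\Delta_\lambda\partial_j$ and average over the signs. This gives
\[
\Big(\sum_\lambda\|L_u\Delta_\lambda z\|^2\Big)^{1/2}\lesssim(1+\|\nabla u\|_\infty+\|\nabla u'\|_\infty)\,\|z\| .
\]
Lemma~\ref{dyadic} and Gronwall's inequality yield \eqref{diff}.
\end{proof}

\section{Intermezzo}\label{inter}

For $s\le s_{crit}$ the energy no longer controls \eqref{control}. In this section we separate the stationary modes from the propagating ones, and measure how far the speeds of the latter are from being linear in $\xi$. Assumptions I and II are in force.

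\subsection{The stationary part}

Suppose $B\neq0$. By \eqref{invol}, $B^jA^k+B^kA^j=0$. Hence a smooth solution satisfies
\[
\partial_tB(\partial)u=-\tfrac12\,\partial_j\partial_k(B^j\mathcal F^k+B^k\mathcal F^j)(u)=0,
\]
that is,
\be\label{cons}
B(\partial)u(t)=B(\partial)u_0 .
\ee
Also by \eqref{invol}, the range of $A(u,\xi)$ equals $V(\xi)$, and $\R^N=V(\xi)\oplus\ker A(u,\xi)$. The number $m=\dim V(\xi)$ is both a nullity and a rank. It is thus upper and lower semicontinuous, and so constant on $\R^d\setminus0$. Consequently the projection $\Pi(u,\xi)$ onto $V(\xi)$ along $\ker A(u,\xi)$ is smooth. It is the spectral projection of $A$ for the nonzero eigenvalues. Since $I-\Pi$ vanishes on $\ker B$,
\be\label{ell}
I-\Pi(u,\xi)=(I-\Pi(u,\xi))\,B(\xi)^+B(\xi),
\ee
where the Moore--Penrose inverse $B(\xi)^+$ is smooth and homogeneous of degree $-1$.

If $B=0$ we set $m=N$ and $\Pi=I$. Then \eqref{cons} and \eqref{ell} are trivial.

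\subsection{The propagating part}

Let $\Lambda(u,\xi)\subset\R$ be the spectrum of $A(u,\xi)$ restricted to $V(\xi)$. It is the set of roots $\tau$ of
\[
p(u;\tau,\xi)=\tau^{m-N}\det(\tau-A(u,\xi)),
\]
a homogeneous polynomial of degree $m$ in $(\tau,\xi)$. It is monic in $\tau$ and has real roots, so any linear factor is a multiple of $\tau-y\cdot\xi$ with $y\in\R^d$. Put
\[
Z(u,y,\delta)=\{\theta\in\mathbb S^{d-1}:\ \dist(y\cdot\theta,\Lambda(u,\theta))\le\delta\}.
\]
For $0<\sigma\le1$, we say that \emph{condition $(D_\sigma)$} holds on $\cO$ if for each compact $K\subset\cO$,
\[
|Z(u,y,\delta)|\le C_K\,\delta^\sigma\qquad\text{for all }u\in K,\ y\in\R^d,\ \delta>0 .
\]

\begin{lemma}\label{sub}\
\begin{enumerate}
\item[a)] If $p(u;\cdot)$ has no linear factor for any $u\in\cO$, then $(D_{1/m})$ holds.
\item[b)] If $d\ge3$ and $0\notin\Lambda(u,\xi)$ for all $u\in\cO$ and $\xi\ne0$, then $(D_{2/m})$ holds.
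\item[c)] If $d=3$ and $p(0;\tau,\xi)=(\tau^2-c_1^2|\xi|^2)(\tau^2-c_2^2|\xi|^2)^2$ with $c_1>c_2>0$, then $(D_{1/2})$ holds on a neighborhood of $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only small $\delta$ need be considered.

a) Let $P(\xi)=p(u;y\cdot\xi,\xi)$, and let $\mathbb B$ be the unit ball. By hypothesis $P\not\equiv0$. In fact
\[
\sup_{\mathbb B}|P|\gtrsim(1+|y|)^m .
\]
For large $y$ this is seen at $\xi=y/|y|$, and for bounded $y$ it follows by compactness. On the set $Y=\{r\theta:\ 0\le r\le1,\ \theta\in Z\}$ we have $|P|\lesssim\delta(1+|y|)^{m-1}$. The Remez inequality of Brudnyi and Ganzburg \cite{BG} states that
\[
\sup_{\mathbb B}|P|\le\big(4d\,|\mathbb B|/|Y|\big)^m\sup_Y|P|
\]
for polynomials of degree at most $m$ and measurable $Y\subset\mathbb B$. Thus $|Z|=d\,|Y|\lesssim\delta^{1/m}$.

b) Choose $c_0\in(0,1)$ such that $c_0\le|\mu|\le1/c_0$ for $\mu\in\Lambda(u,\theta)$, $u\in K$, $|\theta|=1$. Let $\delta\le c_0/2$. If $\theta\in Z$, then $c_0/2\le|y\cdot\theta|\le2/c_0$. In particular, we may assume $|y|\ge c_0/2$. The set
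\[
Y=\{\theta/(y\cdot\theta):\ \theta\in Z\}
\]
lies in the hyperplane $y\cdot\xi=1$ and in the shell $c_0/2\le|\xi|\le2/c_0$. The radial projection from this hyperplane to the sphere has Jacobian $|y|^{-1}|\xi|^{-d}\lesssim1$ on $Y$. Hence $|Z|\lesssim|Y|$, both measures being $(d-1)$-dimensional.

For $\xi\in Y$, one element of $\Lambda(u,\xi)$ is $1+O(\delta)$ and the others are bounded. Thus
\be\label{small}
|p(u;1,\xi)|\lesssim\delta\qquad\text{on }Y .
\ee
On any line $\xi_0+te$, $|e|=1$, the polynomial $p(u;1,\xi_0+te)$ has degree $m$ in $t$. Its leading coefficient is $p(u;0,e)$, of modulus at least $c_0^m$. By Lemma~\ref{area} in Appendix~\ref{appA}, every two-dimensional section of $Y$ has area $O(\delta^{2/m})$. Since $Y$ lies in a fixed ball, Fubini's theorem finishes the proof.

c) We use the notation of b). If $u$ and $\delta$ are small, \eqref{small} shows that $Y=Y_1\cup Y_2$, where $Y_i$ lies in a thin shell about the sphere $|\xi|=1/c_i$. We fix these shells so that they are disjoint. It suffices to consider the compact family of lines $\xi_0+te$ with $|\xi_0|\le2/c_0$.

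For $u=0$ the six complex roots in $t$ are bounded and form two groups: two roots of $1-c_1^2|\xi|^2$, and four roots of $(1-c_2^2|\xi|^2)^2$. Each of these factors is bounded away from zero on the other shell. So the parameters $t$ of points in either shell stay a fixed distance from the roots of the other group. By continuity of roots this persists for small $u$, uniformly in the line. Divide \eqref{small} by the factors belonging to the distant roots. On each line we find a monic quadratic that is $O(\delta)$ on $Y_1$, and a monic quartic that is $O(\delta)$ on $Y_2$. Lemma~\ref{area} gives $|Y|\lesssim\delta+\delta^{1/2}$.
\end{proof}

\section{Below the critical regularity: $s\le\frac d2+1$}\label{below}

In Sections \ref{tech}--\ref{lwp} we suppose that Assumptions I and II and condition $(D_\sigma)$ hold on $\cO$.

\subsection{Technical inequalities}\label{tech}

The first lemma concerns frozen coefficients and is proved in Appendix~\ref{appB}. Here $D=-i\nabla$.

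\begin{lemma}\label{const}
Let $2/\sigma<q<\infty$ and $\bar u\in K$. If $f$ has its spectrum in $\lambda/4\le|\xi|\le4\lambda$, then
\[
\big\|e^{-itA(\bar u,D)}\,\Pi(\bar u,D)f\big\|_{L^q(\R;L^\infty)}\lesssim\lambda^{\frac d2-\frac1q}\|f\| ,
\]
uniformly in $\bar u$ and $\lambda$.
\end{lemma}

With variable coefficients, half of the gain over Bernstein's inequality survives.

\begin{proposition}\label{strich}
Let $2/\sigma<q<\infty$, and let $u$ be a $C^1$ function satisfying \eqref{boot} with $T\le1$. If $w\in C^1([0,T];L^2)$ has its spectrum in $\lambda/2\le|\xi|\le2\lambda$, $\lambda\ge1$, then
\be\label{str}
\|w\|_{L^qL^\infty}\lesssim\lambda^{\frac d2-\frac1{2q}}\big(\|w\|_{L^\infty L^2}+\|L_uw\|_{L^1L^2}\big)+\lambda^{-1}\|B(\partial)w\|_{L^\infty L^\infty}.
\ee
\end{proposition}

\begin{proof}
Let $\ell=\lambda^{-1/2}$ and $\mathcal N=\|w\|_{L^\infty L^2}+\|L_uw\|_{L^1L^2}$. Divide $[0,T]$ into $O(\lambda^{1/2})$ intervals $J$ such that
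\be\label{J}
\int_J(1+b)\,dt\le\ell .
\ee
Choose a Schwartz function $\chi$ with spectrum in $|\xi|\le1/4$ and with $|\chi|\ge1$ on $[0,1]^d$. For $n\in\Z^d$ put $\chi_n(x)=\chi(x/\ell-n)$ and $w_n=\chi_nw$. Then $w_n$ has its spectrum in $\lambda/4\le|\xi|\le4\lambda$, and $\|w\|_\infty\le\sup_n\|w_n\|_\infty$.

Fix $J$, with left endpoint $t_J$. Let $\bar u_n=u(t_J,\ell n)$ and $\Pi_n=\Pi(\bar u_n,D)$. We have $\partial_tw_n+A^j(\bar u_n)\partial_jw_n=g_n$, where
\[
g_n=\chi_nL_uw+\chi_n\big(A^j(\bar u_n)-A^j(u)\big)\partial_jw+(\partial_j\chi_n)A^j(\bar u_n)w .
\]
The equation shows that the spectrum of $g_n$ lies in the same annulus as that of $w_n$. For $t\in J$,
\[
|u(t,x)-\bar u_n|\le b(t)\,|x-\ell n|+\int_Jb\,dt'\le\ell\,\big(b(t)\,|x/\ell-n|+1\big).
\]
Since $\chi$ and $\nabla\chi$ decay rapidly, and $\lambda\ell=\ell^{-1}$, it follows that
\[
\Big(\sum_n\|g_n(t)\|^2\Big)^{1/2}\lesssim\|L_uw(t)\|+\ell^{-1}(1+b(t))\,\|w(t)\| .
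\]
By \eqref{J}, the integral of the right side over $J$ is $O(\mathcal N)$.

The operator $\Pi_n$ commutes with the frozen system. Lemma~\ref{const} and Duhamel's formula give
\[
\|\Pi_nw_n\|_{L^q(J;L^\infty)}\lesssim\lambda^{\frac d2-\frac1q}\Big(\|w_n(t_J)\|+\int_J\|g_n\|\,dt\Big).
\]
Bound the supremum in $n$ by the $\ell^q(\Z^d)$ norm, and use $q\ge2$ and Minkowski's inequality. We get
\[
\Big\|\sup_n\|\Pi_nw_n\|_\infty\Big\|_{L^q(J)}\lesssim\lambda^{\frac d2-\frac1q}\,\mathcal N .
\]
Adding the $q$th powers over the intervals $J$ costs a factor $\lambda^{1/(2q)}$ in the norm.

For the stationary part, \eqref{ell} and Bernstein's inequality give, at each time,
\[
\|(I-\Pi_n)w_n\|_\infty\lesssim\lambda^{-1}\|B(\partial)w_n\|_\infty\lesssim\lambda^{-1}\|B(\partial)w\|_\infty+\lambda^{\frac d2-\frac12}\|w\| .
\]
Together these bounds prove \eqref{str}.
\end{proof}

\subsection{A priori estimates}

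Fix $\varkappa\in(0,1)$ and $s>\frac d2+1-\frac\sigma4$. Choose $q$ such that
\be\label{q}
\frac2\sigma<q<\infty,\qquad s>\frac d2+1-\frac1{2q}.
\ee
Note that $H^s\subset C^{1/2}$.

\begin{proposition}\label{apriori}
Let $K\subset\cO$ be compact, let $K_1$ be a compact subset of its interior, and let $R>0$. There are $M$ and $T\in(0,T_0(K,M)]$, depending only on $K$, $K_1$ and $R$, with the following property. If $u_0\in H^{s+2}$ takes values in $K_1$ and
\be\label{data}
\|u_0\|_{H^s}+\|B(\partial)u_0\|_{C^\varkappa}\le R,
\ee
then the $H^{s+2}$ solution of Theorem~\ref{classical} exists on $[0,T]$, satisfies \eqref{boot}, and obeys
\be\label{Lq}
\|\nabla u\|_{L^q([0,T];L^\infty)}\lesssim R .
\ee
\end{proposition}

\begin{proof}
Choose $M$ so that $\|f\|_{H^s}\le C_sR$ implies $[f]_{1/2}\le M/2$. This is possible because $C_s$ in \eqref{tame} is independent of $M$. Suppose that the solution exists and satisfies \eqref{boot} on an interval $[0,T']$ with $T'\le T\le T_0$. By continuity this is so for small $T'$. Then \eqref{tame} gives $[u(t)]_{1/2}\le M/2$.

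Apply Proposition~\ref{strich} to $w=\Delta_\lambda u$, $\lambda\ge2$. By \eqref{tame} and \eqref{cons},
\[
\|\nabla\Delta_\lambda u\|_{L^qL^\infty}\lesssim\big(\lambda^{\frac d2+1-\frac1{2q}-s}+\lambda^{-\varkappa}\big)R .
\]
For $\lambda=1$ the same bound follows from Bernstein's inequality. By \eqref{q} we can sum in $\lambda$, and we obtain \eqref{Lq} on $[0,T']$. The equation gives $b\lesssim\|\nabla u\|_\infty$, so
\[
\sup_{t\le T'}\|u(t)-u_0\|_\infty\le\int_0^{T'}b\,dt\lesssim T^{1-1/q}R .
\]
If $T$ is small, all three conditions in \eqref{boot} therefore hold with a fixed margin. Moreover, \eqref{tame} with $r=s+2$ bounds $\|u(t)\|_{H^{s+2}}$. By Theorem~\ref{classical} and continuity, the solution and the bounds extend to $[0,T]$.
\end{proof}

\subsection{Low regularity well-posedness}\label{lwp}

\begin{theorem}\label{general}
Suppose that Assumptions I and II and condition $(D_\sigma)$ hold on $\cO$. Let $0<\varkappa<1$ and
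\[
s>\frac d2+1-\frac\sigma4 .
\]
Then \eqref{sys} is well-posed in $H^s$ on $\cO$, with the bound on the data in Remark~\ref{terms} replaced by \eqref{data}. The solutions satisfy \eqref{Lq}.
\end{theorem}

\begin{proof}
Any two solutions in the class of Remark~\ref{terms} satisfy \eqref{boot} on all sufficiently short intervals, with some $K$ and $M$. Uniqueness thus follows from \eqref{diff}.

For existence and continuity we use the Bona--Smith approximation \cite{BS}, in its frequency envelope form \cite{IT}. Let $u_0$ take values in $K_0$ and satisfy \eqref{data}. Put
\[
u_0^n=\sum_{\lambda\le2^n}\Delta_\lambda u_0,\qquad \gamma_n=\sum_{j\ge0}2^{-|n-j|}\,2^{js}\|\Delta_{2^j}u_0\| .
\]
The map $u_0\mapsto(\gamma_n)$ is Lipschitz from $H^s$ to $\ell^2$. Fix a compact neighborhood $K_1\subset\cO$ of $K_0$. For $n\ge n_0(K_0,K_1,R)$, the functions $u_0^n$ take values in $K_1$ and satisfy \eqref{data} with $CR$ in place of $R$. Proposition~\ref{apriori} gives solutions $u^n$ on a common interval $[0,T]$. By Proposition~\ref{energy}, uniformly in $t$,
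\[
\|u^n\|_{H^{s+1}}\lesssim2^n\gamma_n,\qquad\|u^{n+1}-u^n\|\lesssim2^{-ns}\gamma_n .
\]
Since $s\ge1$ and $\gamma_{n+1}\le2\gamma_n$, these bounds imply
\[
2^{js}\|\Delta_{2^j}(u^{n+1}-u^n)\|\lesssim2^{-|j-n|}\gamma_n .
\]
Young's inequality for sequences now gives, for $n'>n$,
\be\label{tail}
\sup_t\|u^{n'}(t)-u^n(t)\|_{H^s}\lesssim\Big(\sum_{i\ge n}\gamma_i^2\Big)^{1/2}.
\ee
Hence $u^n$ converges in $C([0,T];H^s)$ to a solution $u$ with data $u_0$. Estimate \eqref{Lq} passes to the limit by lower semicontinuity, and \eqref{tail} holds with $u$ in place of $u^{n'}$.

Finally, let $u_{0,k}\to u_0$ in $H^s$, where the $u_{0,k}$ take values in $K_0$ and satisfy \eqref{data}. Their envelopes converge in $\ell^2$. By \eqref{tail}, $u_k^n\to u_k$ in $C([0,T];H^s)$ as $n\to\infty$, uniformly in $k$. For fixed $n$, the $u_k^n$ are bounded in $C([0,T];H^{s+1})$, and by \eqref{diff} they converge to $u^n$ in $C([0,T];L^2)$. By interpolation they converge in $C([0,T];H^s)$. Therefore $u_k\to u$ in that space.
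\end{proof}

\subsection{General systems, elasticity and electromagnetism}

\begin{proof}[Proof of Theorem~\ref{main1} a)]
Take $B=0$. Suppose that $u_k\to u$ in $\cO$ and that $\tau-y_k\cdot\xi$ divides $p(u_k;\cdot)$. The $j$th component of $y_k$ is an eigenvalue of $A^j(u_k)$, so a subsequence of $y_k$ converges to some $y$. Then $p(u;y\cdot\xi,\xi)\equiv0$. This proves that the set in question is open. Now apply Lemma~\ref{sub}~a) and Theorem~\ref{general} with $\sigma=1/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2} a) and b)]
System \eqref{el1} is in conservation form, and its symbol is
\be\label{Ael}
A(u,\xi)(v',G')=-\big((D^2W(G)G')\,\xi,\ v'\otimes\xi\big).
\ee
It does not depend on $v$. Let $B(\partial)u=(\partial_kG_{ij}-\partial_jG_{ik})_{i,j,k}$. Then
\[
V(\xi)=\{(v',w\otimes\xi):\ v',w\in\R^d\},
\]
and $BA=0$. On $V(\xi)$ the symbol acts by $(v',w)\mapsto-(Qw,v')$, which is injective. So Assumption~II holds, $m=2d$, and $p=\det(\tau^2-Q(G,\xi))$.

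The matrix $S_0=\diag(I,D^2W(G))$ makes $S_0A$ symmetric. By strong ellipticity it is positive on $V(\xi)$. Hence
\[
S=S_0+k(G)\,|\xi|^{-2}B(\xi)^TB(\xi)
\]
is positive definite if the smooth function $k$ is large enough. Since $SA=S_0A$, Assumption~I holds.

No element of $\Lambda(u,\xi)$ vanishes for $\xi\neq0$. As $d\ge2$, this also excludes linear factors of $p$. Lemma~\ref{sub} gives $\sigma=1/4$ if $d=2$, $\sigma=1/d$ if $d\ge3$, and $\sigma=1/2$ for small $G$ in the situation of b). The data $u_0=(\partial_tU(0),\nabla U(0))$ satisfy $B(\partial)u_0=0$, so Theorem~\ref{general} applies. The displacement is $U(t)=U(0)+\int_0^tv\,dt'$. It satisfies $\nabla U=G$ and belongs to $C([0,T];H^{s+1})$.
\end{proof}

The next corollary covers the Kerr law $\mathbf D=(1+|\mathbf E|^2)\mathbf E$, $\mathbf B=\mathbf H$, as well as crystals of any symmetry class.

\begin{corollary}\label{max}
Let $\mathcal E$ be smooth with positive definite Hessian on an open set $\cO\subset\R^6$ containing $0$. In $\R^3$, the system
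\[
\partial_t\mathbf D=\curl\mathbf H,\qquad\partial_t\mathbf B=-\curl\mathbf E,\qquad(\mathbf E,\mathbf H)=\nabla\mathcal E(\mathbf D,\mathbf B)
\]
is well-posed in $H^s$ for $s>19/8$, for data whose charges $\dv\mathbf D$ and $\dv\mathbf B$ are bounded in $C^\varkappa$ for some $\varkappa>0$.
\end{corollary}

\begin{proof}
Here $A=\mathcal M(\xi)S$, where $S=\nabla^2\mathcal E$ and $\mathcal M(\xi)(e,h)=(-\xi\times h,\xi\times e)$ is symmetric. So $S$ is a symmetrizer. Let $B(\partial)u=(\dv\mathbf D,\dv\mathbf B)$. Then $V(\xi)$ is the range of $\mathcal M(\xi)$, and $m=4$. If $w\in V(\xi)$ and $Aw=0$, then $Sw\perp V(\xi)$, whence $w\cdot Sw=0$ and $w=0$. Apply Lemma~\ref{sub}~b) and Theorem~\ref{general} with $\sigma=1/2$.
\end{proof}

\section{Norm inflation}\label{infl}

Near a flat point of the slowness surface, a thin wave packet spreads slowly and has time to steepen. The construction below combines the Knapp scaling with the Burgers profile of weakly nonlinear geometric optics \cite{HK} and with the uniform energy estimates of Klainerman and Majda \cite{KM}. Steepening is also the mechanism in \cite{Lind,ACYin}.

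\subsection{Reduction to the Burgers equation}

Write $\eta=(\eta_2,\dots,\eta_d)$.

\begin{proposition}\label{burgers}
Suppose that \eqref{sys} has a symmetrizer $S(u)$ independent of $\xi$. Suppose that there are integers $k_2,\dots,k_d\ge2$, a vector $r_1$, and a continuous function $r(\eta)\in\R^N$, defined near $\eta=0$, with $r_0=r(0)\ne0$, such that
\begin{gather}
|A(0,(1,\eta))\,r(\eta)|\lesssim\sum_{j=2}^d|\eta_j|^{k_j},\label{flat}\\
\big((r_0\cdot\nabla_u)A^1\big)(0)\,r_0+A^1(0)\,r_1=r_0 .\label{gn}
\end{gather}
Then there is norm inflation in $H^s$ for
\be\label{range}
\frac d2<s<\frac d2+1-\sum_{j=2}^d\frac1{2k_j}.
\ee
\end{proposition}

\begin{proof}
\emph{The profile.} Let $\phi_0(X)=g_1(X_1)g_2(X_2,\dots,X_d)$ with $g_1,g_2\in C_c^\infty$. We take $g_1$ odd, with $g_1'\ge-1$ and $g_1(X_1)=-X_1$ on $[-1,1]$. We take $0\le g_2\le1$, with $g_2=1$ near $0$. The solution of
\[
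\partial_T\phi+\phi\,\partial_1\phi=0,\qquad\phi(0)=\phi_0,
\]
is smooth and compactly supported for $0\le T<1$. Where $g_2=1$ and $|X_1|\le1-T$, it equals $-X_1/(1-T)$. Thus $\|\partial_1\phi(T)\|\to\infty$ as $T\to1$, while $\|\phi(T)\|$ is constant. Since $s>1$, interpolation gives
\be\label{blow}
\big\||D_1|^s\phi(T)\big\|\to\infty\qquad\text{as }T\to1 .
\ee

\emph{The rescaled system.} By \eqref{range} we can choose $\nu_j\in(1/k_j,1)$ so that $\nu=\frac12\sum_{j\ge2}\nu_j$ satisfies $0<s-\frac d2<1-\nu$. For small $a>0$ put $h_1=1$, $h_j=a^{\nu_j}$ for $j\ge2$, and $hx=(h_1x_1,\dots,h_dx_d)$. For any $\lambda>0$, the function
\be\label{scale}
u(t,x)=a\,\Phi(a\lambda t,\lambda\,hx)
\ee
solves \eqref{sys} if and only if
\be\label{resc}
\partial_T\Phi+a^{-1}\sum_jh_jA^j(a\Phi)\,\partial_j\Phi=0 .
\ee
Fix $T_1<1$ and an integer $k>d/2+1$. We claim the following. \emph{If $\Phi^a(0)\to r_0\phi_0$ in $H^k$ as $a\to0$, then for small $a$ the solution $\Phi^a$ of \eqref{resc} exists on $[0,T_1]$, and $\Phi^a\to r_0\phi$ in $C([0,T_1];H^k)$.}

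To see this, define
\[
m_a(\zeta)=r(h_2\zeta_2/\zeta_1,\dots,h_d\zeta_d/\zeta_1)\qquad\text{if }|\zeta|<|\zeta_1|\log(1/a),
\]
and $m_a(\zeta)=0$ otherwise. For small $a$ this symbol is well defined, real, even and uniformly bounded. It tends to $r_0$ almost everywhere. By \eqref{flat} and $\nu_jk_j>1$,
\be\label{quasi}
a^{-1}|A(0,h\zeta)\,m_a(\zeta)|\lesssim|\zeta_1|\,a^{-1}\sum_{j\ge2}\big(a^{\nu_j}\log(1/a)\big)^{k_j}=o(1)\,|\zeta_1| .
\ee
Put $\Psi=m_a(D)\phi+\frac a2\,r_1\phi^2$. By dominated convergence, $\Psi\to r_0\phi$ in $C^1([0,T_1];H^{k+1})$. The error made by substituting $\Psi$ in \eqref{resc} is
\[
\mathrm{Err}=\partial_T\Psi+a^{-1}\sum_jh_jA^j(0)\,\partial_j\Psi+\sum_jh_j\,\frac{A^j(a\Psi)-A^j(0)}{a}\,\partial_j\Psi .
\]
By \eqref{quasi}, it converges in $C([0,T_1];H^k)$ to
\[
r_0\,\partial_T\phi+\Big(A^1(0)r_1+\big((r_0\cdot\nabla_u)A^1\big)(0)\,r_0\Big)\phi\,\partial_1\phi ,
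\]
which vanishes by \eqref{gn}.

The difference $z=\Phi^a-\Psi$ satisfies
\[
\partial_Tz+a^{-1}\sum_jh_jA^j(a\Phi^a)\,\partial_jz=-\mathrm{Err}-\sum_jh_j\,\frac{A^j(a\Phi^a)-A^j(a\Psi)}{a}\,\partial_j\Psi .
\]
Let $e(T)=\sum_{|\alpha|\le k}\int\partial^\alpha z\cdot S(a\Phi^a)\,\partial^\alpha z\,dX$, and consider times up to which $\|z\|_{H^k}\le1$. A spatial derivative of a coefficient produces a factor $a$, which cancels $a^{-1}$. Also, $\partial_TS(a\Phi^a)$ is bounded, because $a\,\partial_T\Phi^a$ is bounded by \eqref{resc}. Integration by parts and Moser's inequalities therefore give
\[
e'\le C\,(e+\|\mathrm{Err}\|_{H^k}^2),\qquad e\simeq\|z\|_{H^k}^2,
\]
with constants independent of $a$. Since $e(0)\to0$, Gronwall's inequality and Theorem~\ref{classical} prove the claim.

\emph{Choice of parameters.} Take smooth data $\Phi^a(0)$, supported in a fixed ball and converging to $r_0\phi_0$ in $H^k$; for instance, $r_0\phi_0$ itself. Given $\rho>0$, define $\lambda$ by $a^{1-\nu}\lambda^{s-d/2}=\rho$. As $a\to0$ we have $a\lambda\to\infty$, and hence $\lambda h_j\to\infty$ for every $j$. For the solution \eqref{scale} and $T\le T_1$,
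\[
\big\|u\big(T/(a\lambda)\big)\big\|_{H^s}=\rho\,\big\|(\lambda^{-2}+|hD|^2)^{s/2}\,\Phi^a(T)\big\|\ \longrightarrow\ \rho\,|r_0|\,\big\||D_1|^s\phi(T)\big\| .
\]
First choose $\rho$ so that the limit is less than $\varepsilon$ at $T=0$. Then use \eqref{blow} to choose $T_1$ so that it exceeds $1/\varepsilon$ at $T=T_1$. Finally let $a\to0$. The time $t_*=T_1/(a\lambda)$ and $\sup|u|$ tend to zero, and the support of $u(0)$ shrinks to the origin.
\end{proof}

\begin{remark}\label{simple}
A rotation of $x$, or a substitution $x\to x-ty$, preserves Sobolev norms. The latter replaces $A(u,\xi)$ by $A(u,\xi)-y\cdot\xi$. Suppose that $\mu(u,\xi)$ is a simple eigenvalue of $A$ near $(0,e_1)$, and let $r(\eta)$ be a smooth eigenvector at $(0,(1,\eta))$. Take $y=\nabla_\xi\mu(0,e_1)$. Then \eqref{flat} holds in the moving frame if $\mu(0,(1,\eta))$ differs from its first order Taylor polynomial by $O(\sum|\eta_j|^{k_j})$. In that frame $\R^N=\R r_0\oplus\operatorname{ran}A^1(0)$, and the component of $((r_0\cdot\nabla_u)A^1)(0)\,r_0$ along $r_0$ is $(r_0\cdot\nabla_u\mu)\,r_0$. So if $r_0\cdot\nabla_u\mu(0,e_1)\ne0$, then \eqref{gn} holds after multiplying $r$ by a constant.
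\end{remark}

\subsection{General systems}

\begin{proof}[Proof of Theorem~\ref{main1} b) and c)]
b) In a moving frame the linear factor is $\tau$, so that $\xi_jA_0^j$ is singular for every $\xi$. Rotate so that its rank is maximal at $\xi=e_1$. The rank is then constant near $e_1$, and there is a continuous unit vector $r(\eta)$ in the kernel at $\xi=(1,\eta)$. Set
\be\label{model}
A^1(u)=A^1_0+(r_0\cdot u)\,I,\qquad A^j(u)=A_0^j\quad(j\ge2).
\ee
Then \eqref{gn} holds with $r_1=0$, and \eqref{flat} holds with arbitrarily large $k_j$. Apply Proposition~\ref{burgers} and return to the original frame.

c) Let $(A_0^1)_{ij}=\delta_{i+j,N+2}$ and $(A_0^2)_{ij}=\delta_{i+j,N+1}$. Then $\det(\xi_jA_0^j)=\pm\xi_2^N$, and $0$ is a simple eigenvalue of $A^1_0$. Consequently $A_0^1+\eta A_0^2$ has exactly one eigenvalue near $0$, and this eigenvalue is $O(|\eta|^N)$. If $\tau-y\cdot\xi$ divided the characteristic polynomial, then $y\cdot\xi$ would divide $\xi_2^N$. We would have $y=(0,y_2)$ with $y_2\ne0$, and the small eigenvalue would be $y_2\eta$. This is impossible for $N\ge2$, so there is no linear factor. Let $r(\eta)$ be a smooth unit eigenvector for the small eigenvalue. Then \eqref{model} satisfies \eqref{gn}, and \eqref{flat} with $k_2=N$.
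\end{proof}

\subsection{Elastic materials in the case $d=3$}

\begin{lemma}\label{elinfl}
Let $\bar G\in\cG$, and suppose that $W(G)+c\,((\tr G)^2-\tr G^2)$ has positive definite Hessian at $\bar G$ for some $c\in\R$. Let $n,n_2,n_3$ be an orthonormal basis. Let $\kappa(\xi)$ be an eigenvalue of $Q(\bar G,\xi)$ that is simple at $\xi=n$, with eigenvector $w$ there. Suppose that
\be\label{third}
D^3W(\bar G)[w\otimes n,w\otimes n,w\otimes n]\ne0,
\ee
and that $\sqrt{\kappa(n+\eta_2n_2+\eta_3n_3)}$ differs from its first order Taylor polynomial by $O(|\eta_2|^{k_2}+|\eta_3|^{k_3})$. Then, in the range \eqref{range}, norm inflation holds for the perturbations $\tilde U=U-\bar Gx$ of the homogeneous state. They can be taken supported in the unit ball for $0\le t\le t_*$.
\end{lemma}

\begin{proof}
The added term is a quadratic null Lagrangian. It changes neither \eqref{el}, nor $Q$, nor \eqref{third}. After adding it, $\diag(I,D^2W)$ is a symmetrizer for \eqref{el1} near $(0,\bar G)$. We take this point as the origin for $u$, and $n,n_2,n_3$ as coordinate axes.

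By \eqref{Ael}, $\mu=\sqrt{\kappa(n)}$ is a simple eigenvalue of $A$, with eigenvector $r_0=(-\mu w,w\otimes n)$. The derivative of the eigenvalue $\kappa$ with respect to $G$ in the direction $w\otimes n$ is the expression \eqref{third} divided by $|w|^2$. By Remark~\ref{simple}, Proposition~\ref{burgers} applies after rescaling $w$.

It remains to choose data that come from a displacement. Since $g_1$ is odd, $\phi_0=\partial_1\psi_0$ with $\psi_0\in C_c^\infty$. Take
\[
\tilde U(0,x)=a\lambda^{-1}\,w\,\psi_0(\lambda\,hx),\qquad\partial_t\tilde U(0,x)=-a\mu\,w\,\phi_0(\lambda\,hx).
\]
The corresponding $\Phi^a(0)$ have a fixed support and differ from $r_0\phi_0$ by $O(h_2+h_3)$ in $H^k$. They are thus admissible in the proof of Proposition~\ref{burgers}. The statement about supports follows from the finite speed of propagation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2} c)]
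Consider the material \eqref{svk}, and put $g=c_1^2-c_2^2>0$. With $c=c_2^2/2$, the modified energy in Lemma~\ref{elinfl} has the quadratic part $\frac12c_2^2|G|^2+\frac12g\,(\tr G)^2$. Its Hessian is therefore positive near $G=0$.

Let $F=I+\bar G=\diag(f_1,f_2,f_3)$, with $f_1<f_2<f_3$ all close to $1$. When $F$ is replaced by $F+\tau\,w\otimes\xi$, the strain $E$ becomes
\[
E+\frac\tau2\,(Fw\otimes\xi+\xi\otimes Fw)+\frac{\tau^2}2\,|w|^2\,\xi\otimes\xi .
\]
Differentiating \eqref{svk} in $\tau$, we find
\begin{gather}
Q(\xi)=(\xi\cdot\Sigma\xi)\,I+c_2^2|\xi|^2F^2+g\,F\xi\otimes F\xi,\label{Qsvk}\\
D^3W(\bar G)[w\otimes\xi,w\otimes\xi,w\otimes\xi]=3c_1^2\,|w|^2|\xi|^2\,(w\cdot F\xi),\label{Wsvk}
\end{gather}
where $Q(\xi)=Q(\bar G,\xi)$ and $\Sigma=(c_1^2-2c_2^2)(\tr E)I+2c_2^2E$ is diagonal.

Let $n=(\cos\varphi,0,\sin\varphi)$, $0\le\varphi\le\pi/2$. The matrix $Q(n)-(n\cdot\Sigma n)I$ has the eigenvector $e_2$, with eigenvalue $c_2^2f_2^2$. On the plane $e_2^\perp$ it has one eigenvalue close to $c_1^2$ and one, called $z(\varphi)$, close to $c_2^2$. Let $w(\varphi)\in e_2^\perp$ be a continuous unit eigenvector for $z(\varphi)$. Then
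\be\label{nonzero}
w\cdot Fn\ne0\qquad\text{for }0<\varphi<\pi/2 .
\ee
Indeed, if $w\cdot Fn=0$, then by \eqref{Qsvk} $w$ is an eigenvector of $F^2$. So $w=\pm e_1$ or $w=\pm e_3$, and neither is orthogonal to $Fn$.

We have $z(0)=c_2^2f_3^2$ and $z(\pi/2)=c_2^2f_1^2$. Let $\varphi_0\in(0,\pi/2)$ be the largest solution of $z(\varphi)=c_2^2f_2^2$. For $\varphi_0<\varphi\le\pi/2$, the least eigenvalue $\kappa(\xi)$ of $Q(\xi)$ is simple at $\xi=n$, with eigenvector $w$. By reflection symmetry, $\kappa$ is even in $\xi_2$. Furthermore,
\[
Q(n+\eta e_2)=Q(n)+\eta\,gf_2\,(e_2\otimes Fn+Fn\otimes e_2)+\eta^2Q(e_2).
\]
The term linear in $\eta$ maps $w$ to a multiple of $e_2$. Second order perturbation theory gives $\kappa(n+\eta e_2)=\kappa(n)+\Gamma(\varphi)\,\eta^2+O(\eta^4)$, where
\[
\Gamma(\varphi)=w\cdot Q(e_2)\,w-\frac{g^2f_2^2\,(w\cdot Fn)^2}{c_2^2f_2^2-z(\varphi)} .
\]
At $\varphi=\pi/2$ we have $w\cdot Fn=0$, so $\Gamma>0$. By \eqref{nonzero}, $\Gamma\to-\infty$ as $\varphi\searrow\varphi_0$. Fix $\varphi\in(\varphi_0,\pi/2)$ with $\Gamma(\varphi)=0$.

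Take $n_3=e_2$, and let $n_2$ complete the orthonormal basis. The function $\sqrt{\kappa(n+\eta_2n_2+\eta_3n_3)}$ is smooth near $0$ and even in $\eta_3$, and its Taylor series has no $\eta_3^2$ term. Its first order Taylor remainder is therefore
\[
O(\eta_2^2+|\eta_2|\,\eta_3^2+\eta_3^4)=O(\eta_2^2+\eta_3^4).
\]
Condition \eqref{third} follows from \eqref{Wsvk} and \eqref{nonzero}. So Lemma~\ref{elinfl} applies with $(k_2,k_3)=(2,4)$, that is, for $\frac32<s<\frac52-\frac14-\frac18=\frac{17}8$.

We now transfer the inflation to the unstrained state. Let $\chi\in C_c^\infty$ equal $1$ for $|x|\le3$, and let $\bar U$ be the smooth solution with data $(\chi\,\bar Gx,0)$. On a short time interval its Sobolev norms are $O(|\bar G|)$, and $\bar U=\bar Gx$ for $|x|\le2$. The perturbation $\tilde U$ of Lemma~\ref{elinfl} is supported in $|x|\le1$, so $\bar U+\tilde U$ solves \eqref{el}. Since $\bar G$ can be taken arbitrarily small, the first assertion is proved.

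For the second assertion take
\[
W=\frac12E_{11}^2-\frac23E_{11}(E_{22}+E_{33})+\frac83(E_{12}^2+E_{13}^2)+\sum_{j,k\ge2}E_{jk}^2 .
\]
This is a positive definite form in $E$, invariant under rotations about $e_1$. The Hessian condition of Lemma~\ref{elinfl} holds at $\bar G=0$ for small $c>0$, because $-\tr G^2=|G|^2$ for skew $G$. In block form,
\[
Q(0,(1,\eta))=\begin{pmatrix}1+\frac43|\eta|^2&\frac23\eta^T\\[2pt]\frac23\eta&\frac43I+O(|\eta|^2)\end{pmatrix}.
\]
The eigenvalue near $1$ is simple and even in $\eta$. It equals
\[
1+\frac43|\eta|^2-\frac{4/9}{1/3}\,|\eta|^2+O(|\eta|^4)=1+O(|\eta|^4).
\]
Finally, $W(\tau\,e_1\otimes e_1)=\frac12(\tau+\frac12\tau^2)^2$ has third derivative $3$ at $\tau=0$. Lemma~\ref{elinfl} applies with $n=w=e_1$ and $(k_2,k_3)=(4,4)$, which gives the range $\frac32<s<\frac94$.
\end{proof}

\appendix

\section{An estimate on sublevel sets}\label{appA}

Applying a one-dimensional sublevel estimate on parallel lines would give the exponent $1/m$ in the following lemma. Using all lines doubles it.

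\begin{lemma}\label{area}
Let $Y\subset\R^2$ be a bounded Borel set. Suppose that for every line, parametrized by arclength $t$, there is a monic complex polynomial $P(t)$ of degree $m$ such that $|P|\le\delta$ at the points of $Y$ on that line. Then $|Y|\le8\pi m\,\delta^{2/m}$.
\end{lemma}

\begin{proof}
Put $\epsilon=\delta^{2/m}$, and let $I\subset\R$ be the section of $Y$ by a line. If $t,t'\in I$, then $|P(t)P(t')|\le\delta^2$. So the real part $x$ of at least one root of $P$ satisfies $|t-x|\,|t'-x|\le\epsilon$.

Fix $x$ and $t\ne x$, and consider the $t'$ that satisfy this inequality and also $|t'-x|\le|t-x|$. They lie in an interval of length $2\epsilon/|t-x|$, and $|t-t'|\le2|t-x|$ for each of them. The integral of $|t-t'|$ over these $t'$ is thus at most $4\epsilon$. Summing over the $m$ roots and using the symmetry between $t$ and $t'$, we get
\[
\int_I\!\int_I|t-t'|\,dt'\,dt\le8m\epsilon\,|I| .
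\]
Let $I_{\varphi,\rho}$ be the section by the line with direction $(\cos\varphi,\sin\varphi)$ at signed distance $\rho$ from the origin. Write the difference of two points of $Y$ in polar coordinates. This gives the Blaschke--Petkantschin formula, and with it
\[
|Y|^2=\int_0^\pi\!\!\int_\R\int_{I_{\varphi,\rho}}\int_{I_{\varphi,\rho}}|t-t'|\,dt'\,dt\,d\rho\,d\varphi\le8m\epsilon\int_0^\pi\!\!\int_\R|I_{\varphi,\rho}|\,d\rho\,d\varphi=8\pi m\epsilon\,|Y| .\qedhere
\]
\end{proof}

\section{Strichartz estimates}\label{appB}

\begin{proof}[Proof of Lemma~\ref{const}]
By scaling we may take $\lambda=1$. We omit $\bar u$ from the notation. The matrix $S^{1/2}AS^{-1/2}$ is symmetric, and $\Pi$ is the spectral projection of $A$ for $\Lambda$. Hence, for any function $f$ on $\R$ and any unit vector $\theta$,
\be\label{spec}
|f(A(\theta))\,\Pi(\theta)|\lesssim\max_{\mu\in\Lambda(\theta)}|f(\mu)| .
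\ee
The constant depends only on the bounds for $S$ and $S^{-1}$, and not on the gaps between eigenvalues.

Let $\mathcal T(t)$ be the Fourier multiplier with symbol $e^{-itA}\,\Pi\,S^{-1/2}\beta$. Since $S^{-1}A^T=AS^{-1}$ and $S^{-1}\Pi^T=\Pi S^{-1}$, the operator $\mathcal T(t)\mathcal T(t')^*$ is convolution with $\mathcal K(t-t',\cdot)$, where
\[
\mathcal K(t,x)=(2\pi)^{-d}\int e^{i(x\cdot\xi-tA(\xi))}\,\Pi(\xi)\,S(\xi)^{-1}\beta(\xi)^2\,d\xi .
\]
The matrices $\Pi$ and $S$ are constant along rays, and $A$ is linear. In polar coordinates,
\[
\mathcal K(t,x)=\int_{\mathbb S^{d-1}}\psi\big(x\cdot\theta-tA(\theta)\big)\,\Pi(\theta)\,S(\theta)^{-1}\,d\theta,\qquad
\psi(z)=(2\pi)^{-d}\int_0^\infty e^{irz}\beta(re_1)^2r^{d-1}\,dr .
\]
Here $\psi$ is a Schwartz function. By \eqref{spec}, $\mathcal K$ is bounded. For $|t|\ge1$ put $y=x/t$. Then \eqref{spec} and $(D_\sigma)$ give
\[
|\mathcal K(t,x)|\lesssim\int_{\mathbb S^{d-1}}\big(1+|t|\dist(y\cdot\theta,\Lambda(\theta))\big)^{-2}d\theta\lesssim\sum_{j\ge0}2^{-2j}\,\big|Z(\bar u,y,2^j/|t|)\big|\lesssim|t|^{-\sigma}.
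\]
Since $q>2/\sigma\ge2$, the function $(1+|t|)^{-\sigma}$ belongs to $L^{q/2}(\R)$. By Young's inequality, $\mathcal T\mathcal T^*$ is bounded from $L^{q'}L^1$ to $L^qL^\infty$. By duality, $\mathcal T$ is bounded from $L^2$ to $L^qL^\infty$. Applying $\mathcal T$ to $S(D)^{1/2}f$ proves the lemma.
\end{proof}

\end{document}
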